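\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\def\Br{\mathrm{Br}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ind{\mathrm{Ind}}
\def\ind{\mathrm{ind}}
\def\Rep{\mathrm{Rep}}
\def\Res{\mathrm{Res}}
\def\Gsc{G_{\mathrm{sc}}}
\def\Lsc{L_{\mathrm{sc}}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\ff{\mathfrak{f}}
\def\fs{\mathfrak{s}}
\def\tL{\widetilde{L}}
\def\tM{\widetilde{M}}
\def\tit{\widetilde{\tau}}

\begin{document}

\title{Supercuspidal support and blocks of modulo $\ell$-representations of $p$-adic reductive groups at linear primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

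\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field with residue field $\mathbb{F}_q$ of arbitrary characteristic $p$. We prove that supercuspidal support is unique in characteristic $\ell\neq p$ whenever $\ell$ is linear for $G$. This covers every $\ell$ in inner type $A$, classical and spin groups when $\ell$ and the order of $q$ modulo $\ell$ are odd, and every $G$ when $\ell$ divides $q-1$ but not the order of the Weyl group. For classical groups at these primes, and in the last case, we obtain the Bernstein decomposition. In the last case we also classify all irreducible representations by cuspidal representations of normalisers of Levi subgroups, and show that parabolic induction and restriction preserve semisimplicity.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $F$ whose residue field has $q$ elements and characteristic $p$, and an algebraically closed field $k$ of positive characteristic $\ell\neq p$. Let $G$ be the group of $F$-points of a connected reductive group, $W$ its absolute Weyl group, and $\Rep_k(G)$ the category of its smooth $k$-representations.

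Bernstein's decomposition of the category of complex representations rests on the uniqueness of supercuspidal support. Over $k$ a cuspidal representation need not be supercuspidal, and uniqueness can fail: this happens for $\mathrm{Sp}_8(F)$ when $\ell$ divides $q^2+1$ (\cite{Da2}, \cite{Du}). Uniqueness was proved for $\GL_n$ in \cite{V2}, for its inner forms in \cite{MS}, and for the unramified group $\mathrm{U}(2,1)$ with $p$ odd in \cite{Ku}. Cui \cite{C1} proved it for the Levi subgroups of $\SL_n$, with the Bernstein decomposition as the aim, and her article is our starting point. For $\GL_n$ and its inner forms the decomposition is obtained in \cite{V2}, \cite{Helm} and \cite{SeSt}. All these results depend on a theory of types. So do the decompositions of \cite{HKSS} for classical groups with $p$ odd, and of \cite{DF} for tame groups with $p\nmid|W|$. For arbitrary $G$ and $p$, the only case we know to have been treated is that of banal $\ell$ (see \cite{DHKM2}).

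In this article we go beyond the banal case with no assumption on $p$, on the characteristic of $F$, or on the ramification of $G$. We call $\ell$ \emph{elliptic} for a simply connected semisimple group if some anisotropic maximal torus has a rational point of order $\ell$. We call $\ell$ \emph{linear} for $G$ if it is elliptic only for those simple factors of Levi subgroups which are of inner type $A$ (Definition \ref{linear}). The results are the following.
\begin{enumerate}
\item If $\ell$ is not elliptic for a simply connected semisimple group, then all its irreducible cuspidal $k$-representations are projective, hence supercuspidal (Theorem \ref{proj}). The converse holds when $F$ has characteristic $0$ (Proposition \ref{converse}).
\item If $\ell$ is linear for $G$, then every irreducible $k$-representation of $G$ has a unique supercuspidal support (Theorem \ref{unique}). Linear primes include all primes in inner type $A$, and all odd primes modulo which $q$ has odd order for classical and spin groups. For any $G$ they include the primes with $\ell\mid q-1$ and $\ell\nmid|W|$.
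\item For classical groups at these primes, and for any $G$ when $\ell\mid q-1$ and $\ell\nmid|W|$, the blocks of $\Rep_k(G)$ are indexed by the inertial classes of supercuspidal pairs (Theorem \ref{blocks}).
\item If $\ell\mid q-1$ and $\ell\nmid|W|$, there is a canonical bijection
$$\mathrm{Irr}_k(G)\ \longrightarrow\ \coprod_{M}\ \{X\in\mathrm{Irr}_k(N_G(M)) : X|_M\text{ is cuspidal}\},$$
where $M$ runs over the Levi subgroups up to conjugacy. Parabolic induction and restriction preserve semisimplicity, and parabolic induction corresponds to induction between the normalisers (Theorems \ref{class} and \ref{semisimple}).
\end{enumerate}
For $\GL_n$, the last situation is the limit case studied by Vign\'eras in \cite[Appendix B]{CHT}. The shape of the classification is that of the twisted extended quotients known for complex representations \cite{So}; here the bijection is given by a functor. For finite reductive groups, linear primes are studied in \cite{GHM} and \cite{GrHi}, and the case $\ell\mid q-1$ in \cite{Pu}. These works guided our statements, but we do not reduce to finite reductive groups, and types enter only through quoted results on $\GL_m(D)$.

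In Section \ref{sec3} we restrict representations to finite $\ell$-subgroups. The use of Smith theory for $p$-adic groups is due to Treumann and Venkatesh \cite{TV}. Its compatibility with Jacquet modules, for a group of order $\ell$, is found in the work of Dhar and Nadimpalli \cite{DN}; Proposition \ref{smith} is a version for arbitrary $\ell$-groups. We combine it with the idempotents of Meyer and Solleveld \cite{MeSo}, which let us test projectivity of a cuspidal representation on finite subgroups.

In Section \ref{sec4} we separate the factors of inner type $A$ from the others and prove uniqueness and the block decomposition. As in \cite{C1}, we first describe the support by restriction from a larger group. A multiplicity one property from \cite{MS} then replaces the Whittaker model. In Section \ref{sec5} we show that when $\ell\mid q-1$ a Jacquet module is a Brauer quotient, so that it carries an action of the normaliser of the Levi subgroup.

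We do not determine for which non-linear primes uniqueness holds, and we treat blocks over $k$ only, not over its ring of Witt vectors.

\section{Cuspidal and supercuspidal representations}

\paragraph{Basic notations}
Representations are smooth and defined over $k$ unless stated otherwise. We use the same letter for an algebraic group and its $F$-points. Fix a square root of $q$ in $k$, equal to $1$ if $\ell\mid q-1$. For a parabolic subgroup $P=MN$, let $i_P$ and $r_P$ be normalised parabolic induction and restriction. We write $A_M$ for the split centre of $M$, $M^0$ for the subgroup generated by the compact subgroups of $M$, and $W(M)=N_G(M)/M$. The simply connected cover of the derived group of $G$ is $\Gsc$.

\begin{defn}
A representation $V$ is cuspidal if $r_PV=0$ for all proper $P$. An irreducible representation is supercuspidal if it is not a subquotient of $i_P\sigma$ with $P$ proper and $\sigma$ irreducible. The supercuspidal support of an irreducible $\pi$ consists of the pairs $(M,\sigma)$, with $\sigma$ supercuspidal, such that $\pi$ is a subquotient of $i_P\sigma$ for some $P$ with Levi component $M$. It is called unique if it is a single conjugacy class.
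\end{defn}

We use freely the results of \cite[II.2, II.5]{V1}: admissibility of irreducible representations, the geometric lemma, existence and uniqueness of cuspidal support, compactness modulo the centre of cuspidal representations, preservation of finite length by $i_P$ and $r_P$, and finite length of finitely generated admissible representations. We also quote three results.

\begin{itemize}
\item[(F)] \cite[Theorem 1.2, Corollaries 1.3--1.5]{DHKM1}. A finitely generated representation $V$ is noetherian. The image of the centre of $\Rep_k(G)$ in $\End(V)$ is a finitely generated algebra, over which $V$ is admissible. The functor $i_P$ is left adjoint to $r_{\overline P}$, and it preserves projectives.
\item[(C)] \cite[\S\S2--3]{HV}. Let $H\to G$ be a morphism inducing a central isogeny of derived groups. The image $\overline H$ of $H$ is closed and normal, with abelian quotient. The restriction to $H$ of an irreducible representation of $G$ is semisimple of finite length, and every irreducible representation of $\overline H$ occurs in such a restriction.
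\item[(A)] \cite[\S8]{MS}. Let $D$ be a central division algebra over a local field. An irreducible cuspidal representation $\tau$ of $\GL_m(D)$ has a unique supercuspidal support $(M,\sigma)$. For each $P$ with Levi component $M$, it is the only cuspidal composition factor of $i_P\sigma$, and it occurs once. (It is the unique residually non-degenerate factor.)
\end{itemize}

In the situation of (C), two irreducible representations $\pi_1,\pi_2$ of $G$ with a common component on $H$ differ by a character of $G/\overline H$. Indeed this abelian group has an eigenvector in the non-zero finite-dimensional space $\Hom_H(\pi_1,\pi_2)$. The same argument applies to any group between $\overline H$ and $G$.

Restriction to $H$ commutes with $i_P$ and $r_P$. So an irreducible $\pi$ is cuspidal exactly when a component $\pi'$ is. The same holds for supercuspidality. If $\pi$ is a subquotient of $i_P\rho$, then $\pi'$ is a subquotient of $i_{P}\rho'$ for some component $\rho'$ of $\rho$. Conversely, if $\pi'$ is a subquotient of $i_P\rho'$, choose $\rho$ containing $\rho'$; then some twist of $\pi$ is a subquotient of $i_P\rho$.

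\begin{lem}\label{generic}
Let $\sigma$ be an irreducible cuspidal representation of $M$. Let $\cK$ be a field containing $k[M/M^0]$, and $\chi:M\to\cK^\times$ the tautological character. For $P,P'$ with Levi component $M$, the composition factors $w(\sigma\chi)$, $w\in W(M)$, of $r_{P'}i_P(\sigma\chi)$ have distinct central characters. In particular $\Hom_{\cK[G]}(i_P(\sigma\chi),i_{P'}(\sigma\chi))$ has dimension one.
\end{lem}

\begin{proof}
The factors are given by the geometric lemma. The group $W(M)$ acts faithfully on $X_*(A_M)$, which embeds in $M/M^0$. So the ratio of two of the central characters takes a value transcendental over $k$. Thus $\sigma\chi$ is a direct summand of multiplicity one, and Frobenius reciprocity applies.
\end{proof}

\paragraph{Reduction to cuspidal cases}
Suppose that the irreducible representation $\pi$ embeds in $i_R\tau$, with $\tau$ an irreducible cuspidal representation of a Levi subgroup $L$. If $\pi$ is a subquotient of $i_P\sigma$ with $\sigma$ supercuspidal, then $\tau$ is a subquotient of $r_Ri_P\sigma$. By the geometric lemma, a conjugate of $(M,\sigma)$ belongs to the supercuspidal support of $\tau$. Hence uniqueness for $\tau$ implies uniqueness for $\pi$ (see also \cite[\S2]{C1}).

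\section{$k$-representations of finite $\ell$-subgroups}\label{sec3}

\subsection{Brauer quotients and parabolic restriction}

For a finite $\ell$-group $Q$ and a $k[Q]$-module $V$, the Brauer quotient is
$$\Br_Q(V)=V^Q\Big/\sum_{Q'\subsetneq Q}\mathrm{tr}_{Q'}^{Q}(V^{Q'}).$$
This functor is additive and commutes with filtered colimits. It vanishes on modules induced from proper subgroups, and $\Br_Q(V)=V$ if $Q$ acts trivially. The next lemma is a special case of Glauberman's correspondence.

\begin{lem}\label{glaub}
Let $Q$ act continuously on a pro-$p$ group $N_0$ with $N_0^Q=1$, and let $V$ be a smooth representation of $N_0\rtimes Q$. Write $V=V^{N_0}\oplus V(N_0)$, where $V(N_0)$ is the sum of the non-trivial isotypic components. Then $V(N_0)$ is a direct sum of modules $\Ind_{Q'}^QU$, with $Q'\neq Q$ and $U$ a direct summand of $V|_{Q'}$.
\end{lem}

\begin{proof}
The group $Q$ permutes the isotypic components. So it suffices to show that the trivial representation is the only $Q$-stable irreducible representation of $N_0$.

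Let $\overline N$ be the quotient of $N_0$ by a $Q$-stable open normal subgroup. The action is coprime, so $\overline N{}^Q=1$, and all orbits in $\overline N\setminus\{1\}$ have cardinality divisible by $\ell$. It follows that $f\mapsto f(1)$ is a ring homomorphism $k[\overline N]^Q\to k$. The central idempotent of a $Q$-stable irreducible $\eta$ is sent to $(\dim\eta)^2/|\overline N|$, which is non-zero, hence equal to $1$. Two orthogonal idempotents cannot both be sent to $1$.
\end{proof}

\begin{prop}\label{smith}
Let $P=MN$ be a parabolic subgroup of $G$, and $Q\subset M$ a finite $\ell$-subgroup with $N^Q=1$. Let $V\in\Rep_k(G)$.
\begin{enumerate}
\item The natural map $\Br_Q(V)\to\Br_Q(V_N)$ is an isomorphism.
\item If $V_N=0$ and $V$ is projective over every proper subgroup of $Q$, then $V$ is projective over $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $N$ as an increasing union of $Q$-stable compact open subgroups $N_j$. They are pro-$p$ groups, and $V_N=\varinjlim V/V(N_j)$. By Lemma \ref{glaub}, $V(N_j)$ is a direct summand of $V$ with zero Brauer quotient. This gives (1).

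In (2) we have $V=\varinjlim V(N_j)$, and each $V(N_j)$ is projective over $Q$ by Lemma \ref{glaub}. So $V$ is flat over the finite-dimensional algebra $k[Q]$, hence projective.
\end{proof}

\subsection{Projective modules}

In this part $S$ is semisimple and simply connected.

\begin{defn}
The prime $\ell$ is elliptic for $S$ if some anisotropic maximal torus of $S$ has an $F$-point of order $\ell$.
\end{defn}

\begin{prop}\label{local}
Let $\pi$ be an irreducible cuspidal representation of $S$. If $\pi$ is projective over every finite $\ell$-subgroup of $S$, then it is projective in $\Rep_k(S)$.
\end{prop}

\begin{proof}
For a facet $\ff$ of the Bruhat--Tits building, let $S_\ff$ be its stabiliser and $U_\ff$ its Schneider--Stuhler group. We fix the level so large that $\pi^{U_x}\neq0$ for some vertex $x$. The group $U_\ff$ is an open normal pro-$p$ subgroup of $S_\ff$; let $e_\ff$ be the projection onto $\pi^{U_\ff}$. By \cite[\S2.2 and Theorem 2.12]{MeSo}, for each finite convex subcomplex $\Sigma$ the operator
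$$u_\Sigma=\sum_{\ff\subset\Sigma}(-1)^{\dim\ff}e_\ff$$
is an idempotent whose image is the sum of the $\pi^{U_x}$ over the vertices $x$ of $\Sigma$. These subcomplexes exhaust the building. As $\pi$ is irreducible, each $v\in\pi$ satisfies $u_\Sigma v=v$ for all large $\Sigma$.

Since $\pi$ is cuspidal and $S$ has finite centre, the function $g\mapsto e_\ff g^{-1}v$ has compact support. There are finitely many orbits of facets, so $e_\ff v=0$ for all but finitely many $\ff$. We obtain $S$-equivariant maps
$$\pi\longrightarrow\bigoplus_\ff\pi^{U_\ff}\longrightarrow\pi,\qquad v\mapsto(e_\ff v)_\ff,\qquad (v_\ff)_\ff\mapsto\sum_\ff(-1)^{\dim\ff}v_\ff,$$
whose composite is the identity. Hence $\pi$ is a direct summand of the finite sum
$$\bigoplus_{\ff\bmod S}\ind_{S_\ff}^S\pi^{U_\ff}.$$

A Sylow $\ell$-subgroup of $S_\ff$ is finite and maps isomorphically onto one of $S_\ff/U_\ff$. The direct summand $\pi^{U_\ff}$ of $\pi|_{S_\ff}$ is projective over this subgroup. So it is projective over $S_\ff/U_\ff$, and therefore in $\Rep_k(S_\ff)$. Compact induction from an open subgroup preserves projectives.
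\end{proof}

\begin{thm}\label{proj}
Let $\pi$ be an irreducible cuspidal representation of $S$ which is not projective. Then there is a finite $\ell$-subgroup $Q\neq1$ over which $\pi$ is not projective, and such that each element of order $\ell$ in the centre of $Q$ lies in an anisotropic maximal torus of $S$.

In particular, if $\ell$ is not elliptic for $S$, every irreducible cuspidal representation of $S$ is projective.
\end{thm}

\begin{proof}
By Proposition \ref{local}, we can choose a minimal finite $\ell$-subgroup $Q$ over which $\pi$ is not projective. It is non-trivial. Let $s$ be central in $Q$ and of order $\ell$. Then $s$ is semisimple, and by Steinberg's theorem its centraliser $H$ is a connected reductive $F$-subgroup. It contains $Q$.

Suppose that the centre of $H$ has a non-trivial $F$-cocharacter $\mu$. It defines a proper parabolic subgroup $P=MN$, where $M$ is the centraliser of $\mu$. We have $Q\subset H\subset M$, and $N^Q\subset N\cap H=1$. Since $\pi_N=0$, Proposition \ref{smith}(2) contradicts the choice of $Q$.

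So the centre of $H$ is anisotropic. The group $H$ has a maximal torus which is anisotropic modulo the centre \cite[\S10.5]{KP}. This is an anisotropic maximal torus of $S$ containing $s$.
\end{proof}

\begin{cor}\label{super}
Let $\tau$ be an irreducible cuspidal representation of $G$. If $\tau|_{\Gsc}$ has a projective irreducible subquotient, then $\tau$ is supercuspidal. This applies to every $\tau$ when $\ell$ is not elliptic for $\Gsc$.
\end{cor}

\begin{proof}
Let $\pi$ be that subquotient; it is cuspidal. Suppose that $\tau$ is a subquotient of $i_P\sigma$ with $P$ proper. By projectivity, $\pi$ has a non-zero map to $(i_P\sigma)|_{\Gsc}$, which is parabolically induced from a proper parabolic subgroup. This contradicts Frobenius reciprocity.
\end{proof}

The following converse is not used later.

\begin{prop}\label{converse}
If $F$ has characteristic $0$ and $\ell$ is elliptic for $S$, then some irreducible cuspidal representation of $S$ is not projective.
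\end{prop}

\begin{proof}
Let $s$ be of order $\ell$ in an anisotropic maximal torus $T$. Choose a regular $X\in\mathrm{Lie}(T)$, an $s$-stable lattice $\Lambda\subset\mathrm{Lie}(S)$, and a non-trivial character $\psi:F\to k^\times$. Let $B$ be the Killing form.

The element $X$ lies in no proper parabolic subalgebra. So $B(X,\cdot)$ is non-zero on the nilradical $\mathfrak n$ of each of them. Flag varieties are compact, so after scaling $X$ we may assume that $\psi(B(X,\cdot))$ is non-trivial on every $\Lambda\cap\mathfrak n$.

For large $m$, the formula $\theta(\exp Y)=\psi(p^{-m}B(X,Y))$ defines an $s$-invariant character of the pro-$p$ group $K=\exp(p^m\Lambda)$. Extend it to $K\langle s\rangle$ by $\theta(s)=1$. It is non-trivial on $K\cap N$ for every proper parabolic subgroup $MN$. So $V=\ind_{K\langle s\rangle}^S\theta$ is cuspidal, by the Mackey formula.

If all irreducible cuspidal representations were projective, $V$ would be semisimple and projective. It would then be a summand of a sum of representations $\ind_U^S1$ with $U$ open pro-$p$, which are free over $\langle s\rangle$. But $V$ has the trivial representation of $\langle s\rangle$ as a direct summand.
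\end{proof}

\section{$k$-representations of $p$-adic groups at linear primes}\label{sec4}

\subsection{Linear primes}

An almost $F$-simple simply connected group is of \emph{inner type $A$} if it is of the form $\Res_{E/F}\SL_m(D)$.

\begin{defn}\label{linear}
The prime $\ell$ is linear for $G$ if, for every Levi subgroup $L$ and every almost $F$-simple factor $S$ of $\Lsc$ which is not of inner type $A$, it is not elliptic for $S$.
\end{defn}

By a \emph{classical group} we mean a symplectic, special orthogonal or unitary group of any rank, or an inner form of one.

\begin{prop}\label{list}
Let $S=\Res_{E/F}S_0$ with $S_0$ semisimple and simply connected, and let $d$ be the order modulo $\ell$ of the cardinality $q_E$ of the residue field of $E$. Then $\ell$ is not elliptic for $S$ in each of the following cases:
\begin{itemize}
\item[(a)] $\ell$ and $d$ are odd, and $S_0$ is the simply connected cover of the derived group of a classical group;
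\item[(b)] $\ell$ is odd, $d\not\equiv2\pmod4$, and $S_0$ is a special unitary group for the unramified quadratic extension of $E$;
\item[(c)] $d=1$, $S_0$ is absolutely almost simple, and $\ell$ does not divide the order of its Weyl group.
\end{itemize}
If $\Gsc$ is a product of such groups and of groups of inner type $A$, then $\ell$ is linear for $G$.
\end{prop}

\begin{proof}
Let $T$ be an anisotropic maximal torus of $S_0$, and suppose that $t\in T(E)$ has order $\ell$. The Galois group of $E$ acts on $\mu_\ell$ through the powers of $q_E$.

In the symplectic and orthogonal cases, $X^*(T)$ has a sublattice of index at most $2$ with a basis $(e_i)$ on which the Galois group acts by signed permutations. Choose $i$ such that $\zeta=e_i(t)\neq1$. The sum of the Galois orbit of $e_i$ is zero, so $\gamma e_i=-e_i$ for some $\gamma$. Then $\gamma\zeta=\zeta^{-1}$, and $d$ is even.

In the unitary case, $X^*(T)=\mathbb Z^n/\mathbb Z(1,\dots,1)$. The action comes from an action on $\mathbb Z^n$ of the form $\gamma e_i=\varepsilon(\gamma)e_{\gamma(i)}$, where $\varepsilon$ is the character of the quadratic extension. Since $(1,\dots,1)$ is not invariant, $\mathbb Z^n$ has no non-zero invariants. Choosing $i$ as before, we find $\gamma$ with $\varepsilon(\gamma)=-1$ and $\gamma\zeta=\zeta^{-1}$. So $d$ is even. If $\varepsilon$ is unramified, then $q_E^j\equiv-1$ for an odd $j$, and $d\equiv2\pmod 4$. This settles (a) and (b).

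In case (c), the Galois group acts on $X=X_*(T)$ through a group $\Gamma$ of automorphisms of the root system. Each prime dividing $|\Gamma|$ divides the order of the Weyl group, so $\ell\nmid|\Gamma|$. As $\mu_\ell\subset E$, the $\ell$-torsion of $T(E)$ is $(X\otimes\mu_\ell)^\Gamma=X^\Gamma\otimes\mu_\ell=0$.

Finally, if $\Gsc$ is a product as in the statement, so is $\Lsc$ for every Levi subgroup $L$.
\end{proof}

\subsection{First description of supercuspidal support}

Let $L$ be a Levi subgroup of $G$ and $\tau$ an irreducible cuspidal representation of $L$. Write $\Lsc=S_A\times S_X$, where $S_A$ is the product of the factors of inner type $A$. In this part we assume:
\begin{equation}\label{hyp}
\tau|_{S_X}\text{ has a projective irreducible subquotient.}
\end{equation}
By Theorem \ref{proj}, this is automatic if $\ell$ is linear for $G$.

Let $L_A$ be the product of groups $\Res_{E/F}\GL_m(D)$ with derived group $S_A$. Let $L'$ be the fibre product of $L$ and $L_A$ over the adjoint group of $S_A$. The kernel of $L'\to L$ is the centre of $L_A$, an induced torus. So $L'$ is connected reductive, and $L'\to L$ is surjective on $F$-points, as are the induced maps of Levi subgroups. The supercuspidal support of $\tau$ is thus identified with that of its inflation $\tau'$.

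The group $S_A$ embeds diagonally in $L'$ as a normal subgroup. Let $L_X$ be the algebraic quotient $L'/S_A$, so that $(L_X)_{\mathrm{sc}}=S_X$. The two projections give a closed embedding
$$L'\hookrightarrow\tL=L_A\times L_X,$$
whose image contains the derived group. By (C), $\tau'$ is a component of an irreducible cuspidal representation $\tit=\tau_A\otimes\tau_X$ of $\tL$. By \eqref{hyp} and Corollary \ref{super}, $\tau_X$ is supercuspidal. Therefore (A) gives:
\begin{itemize}
\item[($*$)] $\tit$ has a unique supercuspidal support $(\tM,\sigma)$, and $\tM\supset L_X$. For each $P$ with Levi component $\tM$, it is the only cuspidal composition factor of $i_P\sigma$, and it occurs once.
\end{itemize}
Put $M'=\tM\cap L'$, and note that $\tL=L'\tM$.

\begin{prop}\label{first}
Every pair in the supercuspidal support of $\tau'$ is $L'$-conjugate to a pair $(M',\sigma')$, where $\sigma'$ is a component of $\sigma|_{M'}$.
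\end{prop}

\begin{proof}
Let $(M_0',\sigma_0')$ be such a pair. By (C) it comes by restriction from a supercuspidal pair $(\tM_0,\sigma_0)$ of $\tL$. Some composition factor of a parabolic induction of $\sigma_0$ contains $\tau'$, so it is a twist of $\tit$ by a character of $\tL/L'$. After twisting $\sigma_0$ we may assume that it is $\tit$. By ($*$), the pair $(\tM_0,\sigma_0)$ is conjugate to $(\tM,\sigma)$ under $\tL$, hence under $L'$.
\end{proof}

Let $\tM_1\subset\tM$ be the stabiliser of the isomorphism class of a component of $\sigma|_{M'}$. It does not depend on the component, since $\tM/M'$ is abelian. It is open, of finite index, and contains the centre of $\tM$. Put $\tL_1=L'\tM_1$, so that $\tL/\tL_1=\tM/\tM_1$.

Let $\sigma=\bigoplus_{a\in I}\sigma_a$ be the isotypic decomposition under $M'$. By Clifford theory, the $\sigma_a$ are distinct irreducible representations of $\tM_1$, and each of them induces to $\sigma$. We write $i_P\sigma_a$ for parabolic induction from $P\cap\tL_1$ to $\tL_1$.

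\begin{lem}\label{label}
The representation $i_P\sigma_a$ has exactly one cuspidal composition factor $\tau_a$, and $\tau_a$ induces to $\tit$. The $\tau_a$, $a\in I$, are pairwise non-isomorphic and do not depend on $P$.
\end{lem}

\begin{proof}
We have $i_P\sigma=\Ind_{\tL_1}^{\tL}i_P\sigma_a$. For $\rho$ irreducible, the composition factors of $\Ind_{\tL_1}^{\tL}\rho$ are all cuspidal if $\rho$ is, and none is cuspidal otherwise. So the first assertion follows from ($*$).

Taking cuspidal factors in $(i_P\sigma)|_{\tL_1}=\bigoplus_ai_P\sigma_a$ gives $\tit|_{\tL_1}=\bigoplus_a\tau_a$. Since $\Hom_{\tL_1}(\tau_a,\tit)=\End_{\tL}(\tit)=k$, the $\tau_a$ are distinct.

To compare $P$ and $P'$, let $\cK=k((t))$. Choose a character $\chi:\tM/\tM^0\to1+tk[[t]]$ sending a basis to elements algebraically independent over $k$. Over $\cK$, the representations $i_P(\sigma\chi)$ and $i_{P'}(\sigma\chi)$ are irreducible, by generic irreducibility for $\GL_m(D)$ (\cite[Theorem 5.1]{Da1}; see also \cite[\S7]{MS}). By Lemma \ref{generic} they are isomorphic.

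The same lemma shows that the part of $r_{P'}i_P(\sigma_a\chi)$ with the central character of $\sigma\chi$ is $\sigma_a\chi$. So there is no non-zero map $i_P(\sigma_a\chi)\to i_{P'}(\sigma_b\chi)$ for $b\neq a$, and the isomorphism restricts to $i_P(\sigma_a\chi)\cong i_{P'}(\sigma_a\chi)$. The two sides have admissible $k[[t]]$-lattices with reductions $i_P\sigma_a$ and $i_{P'}\sigma_a$. By the Brauer--Nesbitt principle, applied to the invariants under open pro-$p$ subgroups, these reductions have the same composition factors.
\end{proof}

\subsection{Uniqueness of supercuspidal support}

\begin{thm}\label{unique}
Let $\pi$ be an irreducible $k$-representation of $G$ whose cuspidal support $(L,\tau)$ satisfies \eqref{hyp}. Then the supercuspidal support of $\pi$ is unique.

In particular, if $\ell$ is linear for $G$, every irreducible $k$-representation of every Levi subgroup of $G$ has a unique supercuspidal support.
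\end{thm}

\begin{proof}
By the reduction to cuspidal cases, it suffices to treat $\tau'$. By Proposition \ref{first}, we have to compare two pairs $(M',\sigma_a')$ and $(M',\sigma_b')$ in its support, where $\sigma_a'\subset\sigma_a$ and $\sigma_b'\subset\sigma_b$.

For some $P$, the representation $\tau'$ is a component of a composition factor of $i_P\sigma_a$. This factor is cuspidal, so it is $\tau_a$. In the same way $\tau'$ is a component of $\tau_b$. Hence $\tau_b\cong\tau_a\chi$ for a smooth character $\chi$ of $\tL_1/L'$, which we extend to $\tL/L'$.

Inducing to $\tL$ gives $\tit\cong\tit\chi$. By ($*$), there is $w\in L'$ normalising $\tM$ such that $\sigma\chi\cong w(\sigma)$. Restricting to $\tM_1$, we obtain $\sigma_a\chi\cong w(\sigma_c)$ for some $c\in I$.

The cuspidal factor of $i_P(\sigma_a\chi)$ is $\tau_a\chi\cong\tau_b$. That of $i_P(w(\sigma_c))\cong i_{w^{-1}Pw}\sigma_c$ is $\tau_c$. So $c=b$ by Lemma \ref{label}. Restricting the isomorphism $\sigma_a\chi\cong w(\sigma_b)$ to $M'$ gives $\sigma_a'\cong w(\sigma_b')$.
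\end{proof}

\subsection{Blocks}

Uniqueness alone does not give the Bernstein decomposition: a block of $\SL_n(F)$ can contain several inertial classes \cite{C2}. We therefore assume:
\begin{itemize}
\item[(B)] every Levi subgroup of $G$ is a direct product $L_1\times L_2$, where $L_1$ is a product of groups $\Res_{E/F}\GL_m(D)$ and $\ell$ is not elliptic for $(L_2)_{\mathrm{sc}}$.
\end{itemize}
This implies that $\ell$ is linear for $G$. By Proposition \ref{list}, condition (B) holds for classical groups in cases (a) and (b). It also holds for every $G$ when $\ell\mid q-1$ and $\ell\nmid|W|$, with $L_1$ trivial.

\begin{lem}\label{cover}
Assume that $\ell$ is not elliptic for $\Lsc$, and let $\tau$ be an irreducible cuspidal representation of $L$. Then $\tau$ is a quotient of a projective representation whose irreducible subquotients are all unramified twists of $\tau$.
\end{lem}

\begin{proof}
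Let $\overline S$ be the image of $\Lsc$. The group $L^0/\overline S$ is compact abelian and has an open pro-$p$ subgroup. So there is an open subgroup $J\subset L^0$ containing $\overline S$, such that $J/\overline S$ has pro-order prime to $\ell$ and $L^0/J$ is a finite $\ell$-group. It is normal in $L$, and every $k$-character of $L/J$ is unramified.

Let $\rho$ be an irreducible component of $\tau|_J$. By (C) and Theorem \ref{proj}, $\rho|_{\overline S}$ is projective and of finite length. Hence $V\mapsto\Hom_{\overline S}(\rho,V)$ is an exact functor from $\Rep_k(J)$ to smooth representations of $J/\overline S$. Taking invariants under $J/\overline S$ is exact, so $\rho$ is projective.

Thus $\ind_J^L\rho$ is projective and surjects onto $\tau$. Each of its irreducible subquotients contains $\rho$, so it is a twist of $\tau$ by a character of $L/J$.
\end{proof}

The next lemma is Dat's theorem on subquotients \cite{Da2}. We include a proof, which by (F) is valid for every $G$.

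\begin{lem}\label{big}
Let $V$ be any representation of $M$. Every irreducible subquotient $\pi$ of $i_PV$ is a subquotient of $i_P\rho$ for some irreducible subquotient $\rho$ of $V$.
\end{lem}

\begin{proof}
Let $I$ be an injective hull of $\pi$, and $X\subset I$ a finitely generated subrepresentation containing $\pi$. Let $z$ be an element of the centre of $\Rep_k(G)$ which kills $\pi$. As $X$ is noetherian, $\ker z\cap z^nX=0$ for large $n$. Since $\pi$ is essential in $X$, we get $z^nX=0$. By (F), $X$ is admissible, hence of finite length.

So $I$, and therefore $r_{\overline P}I$, is a union of subrepresentations of finite length. Now $\Hom_M(V,r_{\overline P}I)=\Hom_G(i_PV,I)\neq0$. The image of a non-zero map $V\to r_{\overline P}I$ contains an irreducible $\rho$. Then $\Hom_G(i_P\rho,I)\neq0$, so $\pi$ is a subquotient of $i_P\rho$.
\end{proof}

For an inertial class $\fs$ of supercuspidal pairs, let $\Rep_k(G)_\fs$ be the category of representations all of whose irreducible subquotients have supercuspidal support in $\fs$.

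\begin{thm}\label{blocks}
Under (B), we have $\Rep_k(G)=\prod_\fs\Rep_k(G)_\fs$, and each factor is indecomposable.
\end{thm}

\begin{proof}
Let $\pi$ be irreducible, with supercuspidal support in $\fs$. It is a quotient of some $i_R\tau$, where $\tau=\tau_1\otimes\tau_2$ is an irreducible cuspidal representation of a Levi subgroup $L_1\times L_2$.

By the block decomposition for $\GL_m(D)$ \cite{SeSt}, $\tau_1$ is a quotient of a projective $\Pi_1$ whose irreducible subquotients have the same inertial supercuspidal support as $\tau_1$. Let $\Pi_2\to\tau_2$ be given by Lemma \ref{cover}. Then $i_R(\Pi_1\otimes\Pi_2)$ surjects onto $\pi$ and is projective by (F). It lies in $\Rep_k(G)_\fs$ by Lemma \ref{big}.

Every non-zero representation has an irreducible subquotient, so these projectives generate $\Rep_k(G)$. Hence every $V$ is a sum of subrepresentations $V_\fs\in\Rep_k(G)_\fs$. By Theorem \ref{unique}, distinct factors have no irreducible object in common. So the sum is direct, and there are no non-zero maps between distinct factors.

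Let $e$ be a central idempotent of $\Rep_k(G)_\fs$, extended by zero to $\Rep_k(G)$, and let $(M,\sigma)\in\fs$. Let $\cK$ be the fraction field of $k[M/M^0]$. By Lemma \ref{generic}, $e$ acts on all the $\cK$-representations $i_P(\sigma\chi)$ by one and the same scalar, $0$ or $1$. It acts by this scalar on the subrepresentations $i_P(\sigma\otimes k[M/M^0])$, and on their subquotients. These include every irreducible object of $\Rep_k(G)_\fs$. So $e$ is trivial.
\end{proof}

\section{$k$-representations of $p$-adic groups when $\ell$ divides $q-1$}\label{sec5}

We now assume $\ell\mid q-1$. The modulus characters and their square roots are then trivial, so $r_PV=V_N$.

\subsection{The Brauer quotient and parabolic induction}

Fix a Levi subgroup $M$ and put $\cN=N_G(M)$. Let $Q$ be the finite group of elements of $\ell$-power order in $A_M$. It is central in $M$ and normal in $\cN$. So $\Br=\Br_Q$ is a functor from $\Rep_k(G)$ to $\Rep_k(\cN)$. We assume:
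\begin{itemize}
\item[(R)] no root of $A_M$ in $\mathrm{Lie}(G)$ is trivial on $Q$.
\end{itemize}
Then $N^Q=1$ for every parabolic subgroup $MN$.

\begin{lem}\label{roots}
Condition (R) holds for every $M$ if $\ell\nmid|W|$.
\end{lem}

\begin{proof}
Choose a system of absolute simple roots adapted to a parabolic subgroup $MN$, and let $\alpha$ be an absolute root in $N$. There is a Galois orbit of simple roots outside $M$ on which the coefficients of $\alpha$ have a sum $n\neq0$. Let $f$ be the index of connection. Then $f$ times the sum of the fundamental coweights attached to this orbit is a cocharacter $\lambda$ of $A_M$, and $\langle\alpha,\lambda\rangle=fn$.

We have $n\leq2$ in the classical types, $n\leq4$ for $G_2$, $F_4$ and triality forms of $D_4$, and $n\leq6$ in type $E$. So every prime dividing $fn$ divides $|W|$. Hence $\alpha$ is non-trivial on $\lambda(\mu_\ell)\subset Q$.
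\end{proof}

The same proof gives (R) for all odd $\ell$ in types $B$, $C$ and $D$ without triality. For $\GL_m(D)$ it holds for all $\ell\mid q-1$.

Let $\mathcal A$ be the category of representations $V$ of $G$ such that $Q$ acts trivially on $r_PV$ for every $P$ with Levi component $M$. It is stable under subquotients. By Proposition \ref{smith}(1), for $V\in\mathcal A$ the natural map is an isomorphism
\begin{equation}\label{brr}
\Br(V)|_M\cong r_PV.
\end{equation}
In particular $\Br$ is exact on $\mathcal A$.

\begin{prop}\label{mackey}
Let $\tau$ be an irreducible cuspidal representation of $M$, and let $P$ have Levi component $M$. Then $i_P\tau\in\mathcal A$, and restriction of functions to $\cN$ induces an isomorphism $\Br(i_P\tau)\cong\Ind_M^\cN\tau$. For every $V\in\mathcal A$, the functor $\Br$ gives a bijection
\begin{equation}\label{ff}
\Hom_G(V,i_P\tau)\longrightarrow\Hom_\cN(\Br(V),\Ind_M^\cN\tau).
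\end{equation}
\end{prop}

\begin{proof}
The central $\ell$-group $Q$ acts trivially on $\tau$, hence on $\Ind_M^\cN\tau$. So restriction of functions kills the traces from proper subgroups of $Q$, and defines an $\cN$-map $\Br(i_P\tau)\to\Ind_M^\cN\tau$.

This map is surjective. Indeed, let $n\in\cN$ and $v\in\tau$. Choose a compact open subgroup $K$ normalised by $Q$, so small that $PnK\cap\cN=Mn$ and that $P\cap nKn^{-1}$ fixes $v$. The function supported on $PnK$ and given by $xny\mapsto xv$, for $x\in P$ and $y\in K$, is $Q$-invariant. The restrictions of these functions span $\Ind_M^\cN\tau$.

Let $P'$ be any parabolic subgroup with Levi component $M$, and put $Y=r_{P'}i_P\tau$. By the geometric lemma $Y$ has length $|W(M)|$, which is also the length of $\Ind_M^\cN\tau$ over $M$. By Proposition \ref{smith}(1), $\Br(i_P\tau)$ is isomorphic to $\Br_Q(Y)$, a quotient of $Y^Q$. Comparing lengths, we see that $Y^Q=Y$ and that the surjection above is an isomorphism.

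Finally, by \eqref{brr} and Frobenius reciprocity, evaluation at $1$ identifies both sides of \eqref{ff} with $\Hom_M(r_PV,\tau)$.
\end{proof}

\subsection{Classification of irreducible representations}

\begin{thm}\label{class}
Assume $\ell\mid q-1$ and (R). Then $\pi\mapsto\Br(\pi)$ is a bijection from the classes of irreducible representations of $G$ whose cuspidal support lies on $M$, to the classes of irreducible representations of $\cN$ whose restriction to $M$ is cuspidal.
\end{thm}

\begin{proof}
Let $\pi\subset i_P\tau$, with $\tau$ an irreducible cuspidal representation of $M$. Then $\pi\in\mathcal A$, and $\Br(\pi)$ is a subrepresentation of $\Ind_M^\cN\tau$. It is non-zero by \eqref{brr}.

Let $X$ be an irreducible quotient of $\Br(\pi)$. Its restriction to $M$ is a sum of conjugates of $\tau$, so $X$ embeds in $\Ind_M^\cN\tau$. By \eqref{ff}, the composite $\Br(\pi)\to X\to\Ind_M^\cN\tau$ is $\Br(\varphi)$ for a non-zero map $\varphi:\pi\to i_P\tau$. Since $\varphi$ is injective, so is $\Br(\varphi)$. Hence $\Br(\pi)=X$ is irreducible.

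Suppose that $\pi'$ also has cuspidal support on $M$ and that $\Br(\pi')\cong\Br(\pi)$. Then $\pi'\in\mathcal A$, and \eqref{ff} gives an embedding $\varphi:\pi'\to i_P\tau$ such that $\Br(\varphi)$ has image $\Br(\pi)$. By exactness $\varphi(\pi')\cap\pi\neq0$, so $\pi'\cong\pi$.

Finally let $X$ be an irreducible representation of $\cN$ which is cuspidal on $M$, and let $\tau$ be a component of $X|_M$. Then $X$ embeds in $\Br(i_P\tau)$. By exactness, $X$ is a subquotient of $\Br(\pi)$ for some composition factor $\pi$ of $i_P\tau$. By \eqref{brr}, $r_P\pi$ is non-zero and cuspidal, so the cuspidal support of $\pi$ lies on $M$. Thus $\Br(\pi)$ is irreducible and equal to $X$.
\end{proof}

\begin{thm}\label{semisimple}
Assume $\ell\mid q-1$ and $\ell\nmid|W|$. Let $R=LU$ be a parabolic subgroup of $G$.
\begin{enumerate}
\item Every irreducible cuspidal representation of $L$ is supercuspidal.
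\item Let $\rho$ be an irreducible representation of $L$, with cuspidal support on $M\subset L$. Then $i_R\rho$ is semisimple, its components have cuspidal support on $M$, and
$$\Br(i_R\rho)\cong\Ind_{N_L(M)}^{N_G(M)}\Br(\rho).$$
In particular $i_R\rho$ depends only on $L$ and $\rho$, and its decomposition is that of the right-hand side.
\item For every irreducible representation $\pi$ of $G$, the representation $r_R\pi$ is semisimple.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition \ref{list}(c) and Corollary \ref{super}. By Lemma \ref{roots}, Theorem \ref{class} applies to every Levi subgroup.

For (2), first let $\tau$ be an irreducible cuspidal representation of $M$. By (1) and Theorem \ref{unique}, every composition factor of $i_P\tau$ has cuspidal support $(M,\tau)$, hence has a non-zero Brauer quotient. The order of $W(M)$ divides $|W|$, so $\Ind_M^\cN\tau$ is semisimple. By Theorem \ref{class} and \eqref{ff}, each of its irreducible summands is the Brauer quotient of an irreducible subrepresentation of $i_P\tau$. So the quotient of $i_P\tau$ by its socle has zero Brauer quotient, and is therefore zero. Thus $i_P\tau$ is semisimple.

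Applying this to $L$, we see that $\rho$ is a direct summand of a representation $V$ of $L$ parabolically induced from some $(M,\tau)$. So $i_R\rho$ is a direct summand of $i_RV\cong i_P\tau$, for a suitable $P$. This gives the first two assertions of (2). Restriction of functions to $\cN$ defines a map
$$\Br(i_RV)\longrightarrow\Ind_{N_L(M)}^{\cN}\Br(V),$$
which is natural in the representation of $L$. For our $V$ it is an isomorphism, by Proposition \ref{mackey} applied to $L$ and to $G$. So it is an isomorphism for the direct summand $\rho$.

For (3), let $(M,\tau)$ be the cuspidal support of $\pi$, and put $V=r_R\pi$. Let $(M',\tau')$ be the cuspidal support of a composition factor of $V$. Then $\tau'$ is supercuspidal and occurs in a Jacquet module of $i_P\tau$. By the geometric lemma, $M'$ is conjugate to $M$ in $G$.

Let $P'$ run through the standard parabolic subgroups of $L$ whose Levi component is $G$-conjugate to $M$. The kernel of the adjunction map
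$$V\longrightarrow\bigoplus_{P'}i_{P'}r_{P'}V$$
is killed by every $r_{P'}$, so it has no composition factor and is zero. By \eqref{brr} and Theorem \ref{class}, each $r_{P'}V=r_{P'U}\pi$ is the restriction of an irreducible representation of a normaliser to a normal subgroup of finite index. It is therefore semisimple. By (2) applied to $L$, the direct sum is semisimple, and so is $V$.
\end{proof}

\end{document}
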